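# Tight worst-case bounds for file maintenance with optimal scans

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study how to keep a list of $n$ items in an array of size $O(n)$, under insertions and deletions, so that for every $K$ any $K$ consecutive items lie in $O(1)$ segments of length $K$. This is the property that makes a sorted file cheap to scan at every block size. Bulánek, Koucký and Saks proved that a deterministic algorithm that keeps the array sorted needs $\Omega(\log^2 n)$ moves per item. We show that the scanning property alone can be maintained deterministically with $O(\log n)$ moves per update in the worst case. We also show that $\Omega(\log n)$ moves are necessary, even amortized, offline, and with an unbounded array.

As a consequence we obtain a deterministic cache-oblivious dictionary with the worst-case bounds of a B-tree for every block size $B$. It uses linear space, $O(\log_B N)$ transfers per search or update, and $O(1+K/B)$ transfers to scan $K$ keys.

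## 1 Introduction

### File maintenance and scanning

The file maintenance problem, or online labeling with linearly many labels, asks for a changing list of $n$ items to be kept sorted in an array of size $O(n)$ with few moves. Itai, Konheim and Rodeh [IKR81] achieved $O(\log^2 n)$ amortized moves per update, and Willard [Wil92] achieved the same bound in the worst case. Bulánek, Koucký and Saks [BKS12] proved that no deterministic algorithm does better.

A principal motivation for that lower bound was the design of cache-oblivious B-trees [BDF05, BFJ02, BDIW04]. These store their keys in a sorted file with gaps of constant size, so that $K$ consecutive keys can be read with $O(1+K/B)$ block transfers whatever the block size $B$. The file adds a term $\log^2(N)/B$ to the update cost. Consequently they match the ordinary B-tree only when $B=\Omega(\log N\log\log N)$.

Scanning does not require the array to be sorted. It requires only that any $K$ consecutive items lie in $O(1)$ segments of length $K$. We call such a layout *local*. The lower bound of [BKS12] leaves open how much it costs to maintain one.

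### Our results

We show that the cost is $\Theta(\log n)$ moves per update. The upper bound is deterministic, holds for every single update, and uses linear space. The lower bound holds for one fixed sequence of insertions. It therefore applies to amortized cost, to randomized algorithms, and to algorithms that know the sequence in advance.

From the upper bound we derive a cache-oblivious dictionary that has all the worst-case guarantees of a B-tree at once, for every block size. It needs no randomness and no tall-cache assumption. Our constants are large and we have not tried to reduce them.

### Previous bounds

Simpler versions of Willard's worst-case algorithm appear in [BCD+02, BFG+17], with the same $O(\log^2 n)$ cost. Randomization helps against an oblivious adversary. Bender et al. obtained expected cost $O(\log^{3/2}n)$ [BCF+22], and later expected amortized cost $\log n\,(\log\log n)^{O(1)}$ [BCF+24]. The randomized $\Omega(\log n)$ lower bound of [BKS13] concerns sorted arrays and online algorithms, and does not apply to local layouts.

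The closest earlier work is that of Bender, Cole, Demaine and Farach-Colton [BCDF02], who studied scanning without insisting on sorted order. They obtain cheaper updates than file maintenance gives, but their scans either pay an additive $B^\varepsilon$ term or are efficient only in the amortized sense. Bender, Cole and Raman [BCR02] gave a cache-oblivious dictionary with worst-case $O(\log_B N)$ searches and updates, without optimal scans. We use it as an index.

### Proof technique

We start from partial rebuilding [IKR81, And89]. If a subtree is rebuilt whenever a constant fraction of it has changed, an update costs $O(1)$ per level. However, each rebuilt subtree may be denser by a constant factor than the one containing it, and these factors multiply. The classical remedy is to rebuild $\log n$ times more often, which is the source of the second logarithm.

We let the density grow for three generations of rebuilt subtrees. We then restore it by handing out space in proportion to the number of updates. At a node of size $s$ and depth $d$, this calls for a rearrangement about once every $s/d^2$ updates. We can afford this because the space being rearranged is almost empty. It holds only items at least three generations further down, and these form an $O(1/d^2)$ fraction. The intermediate generations are stored in two other zones of memory, which run the same scheme one and two generations out of step.

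To obtain worst-case bounds, large changes must be spread over many updates. There may be $\log n$ nested changes in progress, and each could scatter the same few items. We therefore let a change alter only where items *should* be, and move the items later. A change at a node is allowed only when its items have caught up with all earlier changes of the same kind. This keeps the layout local. The wait is short, because every update inside a waiting node does work for that node. Making the updates in a region pay for its pending work goes back to Willard [Wil92].

The lower bound repeats a constant-size pattern of insertions at $\Theta(\log n)$ scales. Moves are charged to the nodes of a tree over time, in the manner of [PD06].

## 2 The model and main results

### 2.1 A two player game

A *segment* is an interval of memory cells. The adversary controls a list of at most $n$ items. In each step it makes an *update*: it inserts a new item at a rank of its choice, or deletes an item. The algorithm replies with a *layout*, a one-to-one map from items to cells. The cost of the step is the number of items that receive a new cell.

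A layout is *$c$-local* if, for every $K$, any $K$ consecutive items are covered by $c$ segments of length $K$. A sorted array with constant gaps is $O(1)$-local. Conversely, suppose a structure stores each item once and can read any $K$ consecutive items with $O(1+K/B)$ transfers for every $B$. Taking $B=K$ shows that its layout is $O(1)$-local.

Transfers are counted in the ideal-cache model [FLPR99]. We assume that $B\ge2$, that a key takes $O(1)$ words, and that the cache holds a sufficiently large constant number of blocks. We write $\log_B N$ for $1+\log N/\log B$.

### 2.2 The main theorems

**Theorem 1** *There are a constant $c$ and a deterministic online algorithm that maintains a $c$-local layout in $O(n)$ cells and makes $O(\log n)$ moves in every update. On a word RAM it uses $O(n)$ words. Initialization, an update, and finding the item of a given rank each take $(\log n)^{O(1)}$ time in the worst case.*

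**Theorem 2** *For every $c$ there is an $\varepsilon>0$ such that, for all large $n$, there is a sequence of $n$ insertions on which every sequence of $c$-local layouts has total cost at least $\varepsilon n\log n$. This holds for any array size.*

**Theorem 3** *There is a deterministic cache-oblivious dictionary that stores $N$ keys in $O(N)$ words and has the following worst-case bounds for every $B$. A predecessor search, insertion or deletion takes $O(\log_B N)$ transfers. Reporting the next $K$ keys in order from a position found by a search takes $O(1+K/B)$ transfers.*

### 2.3 From local layouts to dictionaries

We first deduce Theorem 3 from Theorem 1, using the following result.

**Proposition 4 ([BCR02])** *There is a deterministic linear-space cache-oblivious dictionary with $O(\log_B N)$ worst-case transfers per predecessor search, insertion and deletion.*

*Proof of Theorem 3.* It suffices to treat a fixed large upper bound $N$ on the number of keys, with polylogarithmic initialization time. Global rebuilding [Ove83] removes this restriction. A new instance of twice the current size is filled at a constant number of keys per update, and updates to the part already copied are applied to both instances.

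*Groups and pages.* Let $\eta=4\lceil\ln 2N\rceil$ and $P=4\eta$. Let $b=(\log N)^{O(1)}$ be a multiple of 120 that is at least $P$ times the time bound of Theorem 1 for $N$ items. Put $Q=8Pb$.

A *page* consists of $\Theta(b)$ words. The pages form a list, which is laid out by an *outer* instance of Theorem 1 with one page per cell. The keys are partitioned into *groups* of consecutive keys, and the groups own consecutive intervals of the page list. A group with $g$ keys and $p$ pages has *imbalance*
$$u=\frac{g}{bp}-1.$$

In its first $P$ pages a group keeps an *inner* instance of Theorem 1 with capacity $Q$. Each occupied cell of this instance holds a key and the position of its successor. The first page also holds a header with the position of the first key and the addresses of the group's pages and of the neighboring headers. An index given by Proposition 4 maps the lower boundary of each group to a fixed word holding the address of its header. We start with one group of $2P$ pages and $2Pb$ dummy keys $+\infty$, which are never deleted.

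Time is divided into *rounds* of $b/120$ updates. Between rounds every group has $P<p<4P$. As in [DS87, LO88], each round serves the group most in need. We keep the groups in lists according to $\lfloor\eta|u|\rfloor$ and choose one from the highest nonempty list.

- If the chosen group has $\eta|u|\ge2$, it gains a last page when $u>0$ and loses its last page when $u<0$.
- If it now has $P$ pages, it is merged with a neighbor. A neighbor exists because of the dummy keys.
- If it has reached $4P$ pages, or the merge gave at least $3P$ pages, it is split. The pages are halved and the keys are divided in proportion.

**Claim 5** *Every group always has $|u|\le1/2$.*

*Proof.* Let $\phi(g,p)=p\cosh(\eta u)$ and let $\Phi$ be the sum of $\phi$ over all groups. We show by induction that $\Phi\le N$ between rounds. This gives $|u|\le1/4$ between rounds.

The effect of a round is a possible page change, then a possible merge and exactly proportional split, and then a change of at most $b/40$ in total in the key counts. The page change alters $\eta u$ by at most $1/2$. Merging averages imbalances, and the last change alters $\eta u$ by at most $1/160$. Hence $|u|\le1/2$ during the round.

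Since $\phi$ is convex and homogeneous of degree one, merging and proportional splitting do not increase $\Phi$. Let $M$ be the largest value of $\cosh(\eta u)$ at the start of the round. We have $\partial\phi/\partial g=(\eta/b)\sinh(\eta u)$, so the change in key counts adds at most $\eta M/20$.

Suppose there is a page change. Throughout it, the chosen group has $\eta|u|\ge1$ and $\cosh(\eta u)\ge e^{-3/2}M\ge M/5$. The derivative
$$\partial\phi/\partial p=\cosh(\eta u)-\eta(1+u)\sinh(\eta u)$$
then has the sign of $-u$ and absolute value at least $(\eta/4)\cosh(\eta u)$. So the page change subtracts at least $\eta M/20$, and $\Phi$ does not grow.

If there is no page change, every group ends the round with $\eta|u|<4$. There are $O(N/b)$ pages, so again $\Phi\le N$. □

Thus the space is $O(N)$, and every group has between $Q/16$ and $Q$ keys.

*The work of a round.* The update of the outer instance is computed at $O(1)$ RAM steps per dictionary update. It relocates $O(\log N)$ pages. We copy these one at a time into a buffer, in list order, and then to their destinations. While a page is being copied, writes to it go to both copies. When the copy is complete, $O(1)$ addresses are changed.

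For a merge or split, we first copy the keys of the old groups, in order, to a scratch array. The old groups stay in service, and updates to the part already copied are logged. We then load one or two new inner instances in a scratch area.

For loading we precompute, for each $g\le Q$, the memory image of an inner instance after $g$ insertions. This takes polylogarithmic time and space. We copy the appropriate image and write the keys into it along its successor pointers. We then replay the log at three entries per update. When the log is empty we switch to the new groups, with $O(1)$ index updates, and copy them page by page to their own pages.

A round thus has $O(1)$ stages that each copy or scan $O(b\log N)$ words, one replay, and $O(b)$ other RAM steps. Processing $O(\log N)$ words per update finishes all of this within the round. By the scan bound below, that costs $O(1+\log(N)/B)=O(\log_B N)$ transfers per update, in addition to $O(1)$ inner operations. The same bound covers finding the highest nonempty list.

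*Transfers.* At any moment each page is in the old outer layout, the new outer layout, the buffer or the scratch area. Hence any $k$ consecutive pages lie in $O(1)$ segments of $O(kb)$ words.

An inner update, or an inner search by bisection on ranks, takes $(\log\log N)^{O(1)}$ time. If $B\le Q$, this is $O(\log_B N)$. If $B>Q$, the whole group lies in $O(1)$ blocks. Together with Proposition 4 this gives the bounds for searches and updates.

For scans it suffices to show that $B$ consecutive keys, with the header entries needed to reach them, lie in $O(1)$ blocks. If $B>Q$, they lie in $O(B/b)$ consecutive pages and we are done. If $B\le Q$, they meet $O(1)$ groups, and in each they occupy $O(1)$ intervals of $O(B)$ words of the inner instance. When $B\le b$, such an interval meets $O(1)$ pages and is contiguous in each. When $B>b$, it lies in $O(B/b)$ consecutive pages. In both cases it meets $O(1)$ blocks, as do the corresponding header entries. □

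It remains to prove Theorems 1 and 2.

## 3 Some preliminaries for the upper bound

### 3.1 Setting the parameters

We set
$$\alpha=\frac1{48},\qquad C_0=\frac{512}{\alpha},\qquad \theta=\frac1{4C_0},\qquad L=\lceil 2\log_{4/3}(2n)\rceil+2,\qquad \lambda=\gamma L.$$
Here $\gamma$ is a large integer constant that is chosen last. Other constants in Sections 4 and 5, including those hidden by $O(\cdot)$, do not depend on $\gamma$.

If $\lambda>n$ then $n$ is bounded and a sorted array suffices. Otherwise we append $\lambda$ dummy items that are never deleted. The list then has between $\lambda$ and $2n$ items, and every inserted item has a successor.

### 3.2 Frames and the live tree

A *frame* $F$ is created from $n_F$ consecutive items. Its *size* $n_F$ never changes. It has $n_F$ *slots* and a fixed binary tree, in which each node $v$ covers an interval of $s(v)$ slots. The root covers all the slots. A node with $s(v)\ge2\lambda$ has children of sizes $\lfloor s(v)/2\rfloor$ and $\lceil s(v)/2\rceil$, and the other nodes are leaves. So a child has between $1/3$ and $2/3$ of the size of its parent. We write $d(v)$ for the depth of $v$ in its frame.

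The *items of $v$* are initially those corresponding to its slots. An inserted item joins the nodes of its successor. The counter $x(v)$ is the number of updates among the items of $v$ since $F$ was created.

A non-root node $v$ may be *rebuilt*. This creates a frame $G$ from the current items of $v$. We call $G$ a *child* of $F$, and $v$ its *carrier*. Everything that was below $v$ is cut off, and the root of $G$ becomes the only child of $v$. Frames that are cut off are *retired*, and their state never changes again. An extra node, the *top*, carries a frame for the whole list and is rebuilt in the same way.

The nodes reachable from the top form the *live tree*. The words "above" and "below" refer to this tree. Its leaves are called *buckets*. The *path* of an update runs from the top to the bucket in which the update occurs.

A frame, live or retired, *stems from* a node $v$ of $F$ if it was created at $v$ or at a descendant of $v$ in the tree of $F$, or descends from such a frame.

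The *rank* of a frame is its number of proper ancestor frames. For a child $G$ of $F$ created at $v$, put
$$d(G)=d(v),\qquad D(G)=d(G)+d(F).$$
A frame carried by the top has $d=D=1$. For every frame $G$ we let $\theta_G=\theta/D(G)$. Each frame also has a *side*, 0 or 1.

### 3.3 Locations and the steps of an update

Every frame has an *item array* with two cells per slot. Every item has a *location*, which is a cell in the item array of a live or retired frame. Section 5 assigns to each location a memory cell, called its *home*.

To *refresh* a bucket, we give its items, in order, the first locations in the bucket's part of the item array, and move them to their homes. A bucket is *stale* until its first refresh and *fresh* afterwards. A rebuild changes no location and moves no item.

Initially the top carries a frame on side 0, whose single bucket is fresh. An update is processed as follows.

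1. Increment the counters on its path.
2. Insert or delete the item, and refresh its bucket.
3. Perform $3\lambda$ *packing steps* (Section 5), each of which moves at most one item.
4. Perform one *rebuilding step* (Section 4), which refreshes at most one bucket.

## 4 Rebuilding keeps the frames balanced

A live node $v$ is *due* in either of two cases:

- $v$ is neither a root nor a carrier, and $x(v)\ge\alpha s(v)$.
- $v$ carries a frame $G$ that is on side 1 or whose root has counter at least $\theta_Gn_G$.

**Rebuilding step.** If no node on the path is due, do nothing. Otherwise take the lowest due node on the path. At or below it, choose a due node $w$ that has no due node strictly below it. If some bucket at or below $w$ is stale, refresh one such bucket. Otherwise rebuild $w$. The new frame gets side 0 if $w$ was carrying a frame on side 1, and side 1 in all other cases.

Rebuilds thus come in pairs, first to side 1 and then to side 0. This will provide free space for each new frame.

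**Lemma 6** *At all times, every live node that is not a carrier has $x(v)\le2\alpha s(v)$, and the root of every live frame $F$ has counter at most $2\theta_Fn_F$.*

We first note three properties that hold as long as these bounds do.

(P1) *Every live node of a frame has $x(v)\le s(v)/8$.* Indeed, a carrier $v$ with parent $p$ has $x(v)\le x(p)\le2\alpha s(p)\le6\alpha s(v)$. So the number of items of $v$, and the size of any frame created at $v$, lie between $\frac78s(v)$ and $\frac98s(v)$. In particular every node has size at least $\frac78\lambda$, and the items of a bucket fit in its part of the item array.

(P2) *A path has at most $L$ nodes, and the values $D(G)$ of its frames sum to at most $L$.* A child $G$ of $F$ has $n_G\le\frac98(\frac23)^{d(G)}n_F\le(\frac34)^{d(G)}n_F$. So the depths that a path descends within its frames sum to at most $\log_{4/3}(2n)$. Both statements follow.

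(P3) *The carriers of $F$ have total size at most $2\theta_Fn_F/\alpha$.* They cover disjoint slots and each has $x(v)\ge\alpha s(v)$. Hence the live children of $F$ have total size at most $n_F/2$, and the live frames below a node $v$ have total size $O(s(v))$.

*Proof of Lemma 6.* Consider the first increment that violates a bound. For roots the second bound implies the first, so there are two cases.

- A non-root node $v$ violates the first bound. Put $s=s(v)$, $T=\alpha s$ and $z=x(v)$, and let $\tau$ be the creation time of its frame.
- A frame $G$ with carrier $v$ violates the second bound. Put $s=n_G$ and $T=\theta_Gs$, let $z$ be its root counter, and let $\tau$ be its creation time.

In both cases $z>2T$, and exactly $z$ updates have passed through $v$ since $\tau$. Also $T\ge\theta s/L\ge4$ when $\gamma$ is large.

We bound the total size of the frames created strictly below $v$ since $\tau$. Pair each frame on side 0 with the frame on side 1 that it replaced. If the pair began at a node $w$ that was not a carrier, its total size is at most $4s(w)\le4x(w)/\alpha$. If it began by replacing a frame $H$, its total size is at most $4n_H$, which is at most $4D(H)/\theta$ times the root counter of $H$. The same bounds cover a side 1 frame with no partner.

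Each counter is charged at most once, and each counts only updates through $v$ after $\tau$. By (P2) the total size is at most $C_1Lz$, where $C_1=4/\alpha+4/\theta$. Therefore at most $2(s+C_1Lz)/\lambda$ buckets have existed at or below $v$ since $\tau$.

The $z-\lceil T\rceil$ updates through $v$ that precede the present one all found $v$ due. Each performed its rebuilding step at or below $v$, and none rebuilt $v$. Each such step either makes a stale bucket fresh or creates a bucket. Hence, for large $\gamma$,
$$z-T-1\le\frac{4(s+C_1Lz)}{\lambda}\le\frac{4T}{\gamma\theta}+\frac{4C_1z}{\gamma}\le\frac{T+z}{4}.$$
Since $T\ge4$, this gives $z\le2T$, a contradiction. □

## 5 Construction of the layout

### 5.1 Areas and windows

A frame $F$ has four *areas* $A_0(F),\dots,A_3(F)$, where $A_j(F)$ has $4^{j+1}n_F$ cells.

The area $A_0(F)$ consists of the item array and the *store*. The store has two *lanes* of $n_F$ cells each.

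For $j=1,2,3$, the area $A_j(F)$ consists of two halves, one for each side, with $2\cdot4^j$ cells per slot in each half. The cells for the slots of a node $v$ form its *window*. If a child $G$ is created at $v$, then $A_{j-1}(G)$ is placed at the start of the window of $v$ in $A_j(F)$, on the side of $G$. It fits because $n_G\le2s(v)$.

The areas $A_0,A_1,A_2$ will be segments of memory. The area $A_3(F)$ is virtual. The parts of it that are needed will be packed into the store of $F$, so we regard it as nested in $A_0(F)$.

For the frames carried by the top we reserve three disjoint *zones* of $O(n)$ cells. Zone $j$ has a fixed place for $A_j$ on each side. By induction, $A_j(F)$ is nested in zone $(\operatorname{rank}(F)+j)\bmod3$.

A frame is *in use* if it is live, or if some item is located in it or in one of its descendants. A frame that goes out of use stays out of use.

**Lemma 7** *Two children of $F$ that are in use and on the same side were created at nodes covering disjoint slots. At most one frame created at the top is in use on each side.*

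*Proof.* Consider a rebuild of $v$. Every item located in a frame that stems from $v$ is an item of $v$. All buckets at or below $v$ are fresh, so these items are located in live frames. Hence the retired frames that stem from $v$ are out of use.

If $v$ carries a frame on side 1, this is the only live child of $F$ that stems from $v$, and the new frame gets side 0. Otherwise all such children are on side 0, since no node below $v$ is due, and the new frame gets side 1. No proper ancestor of $v$ in $F$ has been rebuilt, since $v$ is live. The same argument applies to the top. □

An item is *held* by a node $v$ of $F$ if its location is nested in $A_2(G)$ for a child $G$ of $F$ that stems from $v$. For a live node $v$, these are the items in its window in $A_3(F)$. The next lemma is the reason that packing is cheap.

**Lemma 8** *There is a constant $C_2$ such that a live node $v$ of a frame holds at most $C_2s(v)/(d(v)+1)^2$ items.*

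*Proof.* By (P1) and (P3), at most $O(n_H/D(H))$ items are located in proper descendants of a live frame $H$. This number cannot grow after $H$ retires.

Let $G$ be a child of the frame of $v$ that stems from $v$. A location nested in $A_2(G)$ belongs to a proper descendant of a child $H$ of $G$. By Lemma 7 and (P3), the children of $G$ that are in use have total size $O(n_G/D(G))$. Both $D(G)$ and $D(H)$ are at least $d(G)$. So $O(n_G/d(G)^2)$ items have locations nested in $A_2(G)$.

By Lemma 7, the frames $G$ that are in use have total size $O(s(v))$. Each has $d(G)\ge\max(d(v),1)$. Summing over them proves the lemma. □

We put $\mu(v)=1+C_2s(v)/(d(v)+1)^2$.

### 5.2 Packing the virtual areas

Some nodes of a frame will be declared *solid*; initially none is. A *packing node* is a node with no solid proper ancestor in its frame. Its zone is the zone of its frame's store. It has a bit $f(v)$ and a counter $y(v)$, both initially 0. While $v$ is not solid, $y(v)$ is incremented together with $x(v)$.

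For a node $v$ of depth $d$, define
$$\sigma_d=\frac14\left(\frac1{d+1}+\frac{L-d}{L}\right),\qquad W(v)=C_0x(v)+\lfloor\sigma_ds(v)\rfloor,\qquad \Delta(v)=\frac{(\sigma_d-\sigma_{d+1})s(v)}{C_0}.$$
Explicitly,
$$\Delta(v)=\frac{s(v)}{4C_0}\left(\frac1{(d+1)(d+2)}+\frac1L\right).$$
For large $\gamma$ this gives
$$4\le\frac{s(v)}{4C_0L}\le\Delta(v)\le\frac{\alpha s(v)}2\qquad\text{and}\qquad \mu(v)=O(\Delta(v)).\tag{1}$$

The *span* of a packing node $v$ is an interval of $W(v)$ positions of the store, taken in both lanes. The span of the root starts at position 0. Suppose $v$ is not solid and has children $l$ and $r$. Then the span of $l$ starts where that of $v$ does, and the span of $r$ starts $o(v)$ positions later. The offset is initialized to
$$o(v)=W(l)+\lfloor C_0\Delta(v)\rfloor.\tag{2}$$

The window in $A_3(F)$ of a solid packing node $v$ has $256s(v)$ cells. It is mapped, side 0 followed by side 1, to the start of the span of $v$. The lane used is the parity of the bits $f$ from the root of $F$ to $v$, inclusive. We call the resulting segment the *image* of $v$. The nesting of areas and these images determine the home of each location.

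To *repack* $v$, we flip $f(v)$ and set $y(v)=0$. If $x(v)\ge\alpha s(v)/2$, we declare $v$ solid. Otherwise, if $v$ has children, we reset $o(v)$ by (2) using the current counters.

Repacking moves no item, but it changes the homes of the items held by $v$. An item that is not at its home is *displaced*. An *obstacle* of $v$ is a displaced item that is held by $v$ or sits in the span of $v$. A live packing node is *waiting* if $f(v)=1$ or $y(v)\ge\Delta(v)/2$.

**Packing step for zone $i$.** Consider only packing nodes of zone $i$. If none on the path is waiting, do nothing. Otherwise take the lowest waiting node on the path. At or below it, choose a waiting node $w$ that has no waiting node strictly below it. If $w$ has an obstacle, move one obstacle to its home. Otherwise repack $w$.

Every update performs $\lambda$ packing steps for each zone.

### 5.3 The packing satisfies the required properties

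We will show that every live packing node always satisfies
$$y(v)\le\Delta(v).\tag{3}$$

**Lemma 9** *As long as (3) has held, the following are true.*

1. *The spans of the children of a non-solid packing node are disjoint and lie in its span. The span of the root fits in the store, and $W(v)=O(s(v))$.*
2. *Every image fits in its span, and every carrier in $F$ is solid or has a solid ancestor in $F$.*
3. *Distinct locations of frames in use have distinct homes, and no displaced item sits in one of these homes.*

*Proof.* Since $o(v)$ was last set, $W(l)$ has grown by at most $C_0y(v)\le\lfloor C_0\Delta(v)\rfloor$. Thus $W(l)\le o(v)$. Counters only grow and $x(l)+x(r)\le x(v)$, so
$$o(v)+W(r)\le C_0x(v)+\sigma_{d+1}s(v)+(\sigma_d-\sigma_{d+1})s(v).$$
The left side is an integer, so it is at most $W(v)$. The root has $W\le2C_0\theta n_F+n_F/2=n_F$, and (P1) gives $W(v)=O(s(v))$. This proves part 1.

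A solid node has $W(v)\ge C_0\alpha s(v)/2=256s(v)$. A packing node that is not solid has $x(v)<\alpha s(v)/2+\Delta(v)\le\alpha s(v)$, so it has never been due. This proves part 2, and shows that homes are well defined. They are distinct by part 1 and Lemma 7.

For the rest of part 3 we prove the following invariant. Every displaced item sits in the store of a frame that has a node holding it, outside all images of that frame. Such a cell is not the home of any location of a frame in use.

Only a repack, say of $v$, can affect the invariant. Just before it, $v$ has no obstacles. So the items held by $v$ are at home, in images inside the span of $v$. These images are all in one lane, because no packing node below $v$ in its frame has bit 1. After the repack, all images in the span of $v$ are in the other lane. Hence the newly displaced items satisfy the invariant.

An item that was already displaced is not in the span of $v$, so no new image covers it. It is not held by $v$, so the store in which it sits has not been relocated. □

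By part 3, refreshing a bucket or moving an item home never puts two items in one cell.

**Lemma 10** *Condition (3) always holds.*

*Proof.* Suppose it first fails at $v$. Let $\tau$ be the last moment at which $y(v)$ reached $\lceil\Delta(v)/2\rceil$, and let $t=y(v)-\lceil\Delta(v)/2\rceil$. The node $v$ has been waiting since $\tau$. So $t$ earlier updates performed all $\lambda$ of their steps for its zone at or below $v$. Neither $v$ nor any node of its zone above it has been repacked since $\tau$.

Define
$$\Psi=\sum_w\mu(w)\left(f(w)+\frac{4y(w)}{\Delta(w)}\right),$$
where $w$ ranges over the live packing nodes of this zone strictly below $v$.

Within one frame, the sum of $\mu$ over a subtree of size $s$ is $O(s)$, because $\sum_d(d+1)^{-2}$ converges. By (P3) and (3), $\Psi=O(s(v))$ at time $\tau$. By (1) and (P2), an update through $v$ raises $\Psi$ by $O(L)$. Increments on other paths do not raise it, and neither do rebuilds.

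Repacking a node $w$ below $v$ lowers $\Psi$ by at least $\mu(w)$. If its bit was 0, its term falls from at least $2\mu(w)$ to $\mu(w)$. If its bit was 1, its term falls from at least $\mu(w)$ to 0. By Lemma 8 this decrease pays for the repacking step and for moving home all items it displaces.

Every other step at or below $v$ moves an obstacle of $v$ that was displaced by some other repack. That repack happened before $\tau$. Indeed, since $\tau$ the offsets and images above $v$ have been fixed. So a later repack of a node incomparable with $v$, or in another zone, displaces only items that $v$ does not hold and that stay outside its span. The number of these other steps is therefore at most $\mu(v)+2W(v)=O(s(v))$.

It follows that $t\lambda\le C_3(s(v)+Lt)$ for a constant $C_3$. For large $\gamma$, (1) gives
$$t\le\frac{2C_3s(v)}{\gamma L}\le\frac{\Delta(v)}4.$$
Then $y(v)\le\Delta(v)/2+1+\Delta(v)/4\le\Delta(v)$, a contradiction. □

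## 6 The layout is local

We now fix $\gamma$ large enough for (1) and Lemmas 6 and 10.

### 6.1 Patches

A *patch of length $\ell$* is a set of locations of one of two kinds.

- An interval of $\ell$ cells of an item array.
- For a node $u$ of a frame $F$ with $s(u)=\ell$, and $j\in\{1,2,3\}$, the locations nested in $A_{j-1}(G)$ for the children $G$ of $F$ that stem from $u$.

The *patches of $u$* are its part of the item array and its three patches of the second kind. They contain all locations in frames that stem from $u$.

**Lemma 11** *The items located in a patch of length $\ell$ lie in at most four segments of length $O(\ell)$.*

*Proof.* We define the *footprint* of the patch, a set of memory cells containing all its homes.

- For the first kind, it is the set of homes.
- For the second kind with $j\le2$, it is the window of $u$ in $A_j(F)$.
- For $j=3$, it is the span of $u$ if $u$ is a packing node. Otherwise it is the set of cells to which the window of $u$ is mapped.

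In each case the footprint consists of at most two segments of length $O(\ell)$.

The footprint can grow when $x(u)$ grows. It changes in any other way only when we repack a proper ancestor of $u$ in $F$ (for $j=3$), or a node of an ancestor frame in whose window the patch is nested. Such a node holds all items of the patch. Just before the last such repack, these items were therefore at home, in the footprint of that time.

An item now located in the patch has either stayed in its cell since then, or has been put at its home later. In the latter case it lies in the current footprint. If there has been no such repack, all the items lie in the current footprint. □

**Lemma 12** *Any $K$ consecutive items are located in $O(1)$ patches of length $O(K)$.*

*Proof.* We first show that the items are covered by at most two *pieces*. A piece is either the item set of a live node of size $O(K)$, or a set of at most $K$ consecutive items of one bucket.

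Suppose the items are not all in one bucket. The lowest live node containing them splits them into a suffix of its left child and a prefix of its right child. Take the lowest live node $u$ containing the suffix. If $u$ is a bucket, the suffix is a piece. Otherwise the suffix contains all items of the right child of $u$, and (P1) gives $\frac78\cdot\frac13s(u)\le K$. The prefix is symmetric.

If all buckets of a piece are fresh, its items are located in the patches of its node, or in an interval of at most $K$ cells of an item array.

Now consider a general piece, given by a node $u$ of a frame $F$. An item of $u$ that has been in a refreshed bucket since $F$ was created is located in a patch of $u$. The remaining items have the locations they had just before $F$ was created. At that time they were among $s(u)$ consecutive items, all in fresh buckets by the rebuilding rule. Apply the covering argument at that time to these $s(u)$ items. Each was located in a patch of its piece, so $O(1)$ patches of length $O(s(u))$ suffice.

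Finally, a stale bucket has had no update since its frame was created. So a piece inside it was a set of consecutive items at that time, and the same argument applies. □

### 6.2 Proof of Theorem 1

Lemmas 9 and 10 show that the algorithm maintains a layout in $O(n)$ cells. Lemmas 11 and 12 show that the layout is $O(1)$-local. An update refreshes at most two buckets and makes $3\lambda$ packing steps, so it moves $O(\lambda)=O(\log n)$ items. It remains to describe the implementation.

We keep the items in a balanced tree ordered by rank, and record the location and cell of each. The nodes of a frame are allocated when first visited. An unvisited subtree is still in its initial state, so a rebuild does not have to construct it.

Each allocated node stores its fields and its current number of items. It also stores flags telling whether its subtree contains a stale bucket, a due node, or a waiting node of each zone. The item counts let us find the path of an update and the items of a bucket by rank. A home is computed by following the nesting of areas upwards.

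To find obstacles we keep two more balanced trees of items. One is ordered by memory cell. The other is ordered lexicographically by the sequence of addresses that describes the nesting of a location, using virtual addresses in the areas $A_3$. Repacking does not change this sequence. The items in a span form two ranges of the first tree, and the items held by a node form two ranges of the second. Both trees support marking a range as displaced (by lazy propagation), unmarking an item, and finding a marked item in a range. A repack marks these four ranges. Thus every step takes polylogarithmic time.

The part of the tree that is cut off by a rebuild is kept until no bucket below the new carrier is stale. From then on no location depends on it. It has size $O(s(v))$, where $v$ is the carrier. It retains no older parts, since its buckets were fresh when it was cut off. By (P3) the total space is $O(n)$. Discarded trees go on a free list and are dismantled one record at a time as new records are needed. □

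## 7 A lower bound for local layouts

*Proof of Theorem 2.* We may assume that $c$ is an integer. Let
$$R=8c^3+2,\qquad q=R^c,\qquad S=q^2,\qquad h=\lfloor\log_Sn\rfloor.$$

A *batch* of level 0 is a single insertion. A batch of level $j\ge1$ consists of $S$ batches of level $j-1$, its *children*, which are inserted one after another. The items of a batch are always consecutive in the list.

Number the children $0,\dots,S-1$ by their final order in the list. For $0\le i\le c$, let $Z_i$ be the set of children whose number is divisible by $R^{c-i}$, so that $|Z_i|=qR^i$. The children in $Z_0$ are inserted first, then those in $Z_1\setminus Z_0$, and so on. The input is one batch of level $h$, followed by arbitrary insertions at the end of the list.

We charge a move to a batch $X$ if it happens while $X$ is being inserted and it moves an item of a child of $X$ that was completed at an earlier step. A move is charged to at most one batch.

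**Claim 13** *A batch $X$ whose children have $m$ items each is charged at least $m/2$ moves.*

*Proof.* Suppose not. Then each child $Y$ has more than $m/2$ *fixed* items, which do not move between the completion of $Y$ and the completion of $X$. When $Y$ is completed it is covered by $c$ segments of length $m$. One of them contains more than $m/(2c)$ fixed items of $Y$. Let $a(Y)$ be the cell of one of these items.

A segment of length $km$ contains $a(Y)$ for at most $2c(k+2)$ children. This is because, after extending it by $m$ cells on both sides, it contains more than $m/(2c)$ fixed items of each such child.

Fix $i<c$. When the children in $Z_i$ have just been completed, their $qR^im$ items are consecutive. So their cells $a(Y)$ are covered by $c$ segments of length $qR^im$. Call a child $Y'\in Z_{i+1}\setminus Z_i$ *close* if $|a(Y')-a(Y)|<qm$ for some $Y\in Z_i$. The cells of the close children lie in $c$ segments of length $3qR^im$. So the number of close children in $Z_{i+1}\setminus Z_i$ is at most
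$$2c^2(3qR^i+2)\le8c^2qR^i.$$

Divide the children into $q$ intervals of $q$ consecutive numbers. Each interval has one member of $Z_0$ and $R^i(R-1)$ members of $Z_{i+1}\setminus Z_i$. In at most $8c^2q/(R-1)$ intervals are all of the latter close. Summed over the $c$ values of $i$, this is less than $q$.

Hence some interval contains a child $Y_0\in Z_0$ and, for each $i<c$, a child $Y_{i+1}\in Z_{i+1}\setminus Z_i$ that is not close. The $c+1$ cells $a(Y_0),\dots,a(Y_c)$ are at pairwise distance at least $qm$. But when $X$ is completed, the interval consists of $qm$ consecutive items, which are covered by $c$ segments of length $qm$. This is a contradiction. □

There are $S^{h-j}$ batches of level $j$, and each is charged at least $S^{j-1}/2$ moves. The total cost is at least
$$\frac{hS^{h-1}}2\ge\frac{n\lfloor\log_Sn\rfloor}{2S^2},$$
and $S$ depends only on $c$. □

**Remark.** As in [BKS12], each item occupies exactly one cell. Theorem 2 makes no claim about structures that keep several copies of an item.
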